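\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\col}{Col}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\id}{id}

\title[Closed surfaces and ribbon concordances]{The odd Khovanov maps of closed surfaces and of ribbon concordances}
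\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the odd Khovanov invariant of every closed oriented surface in $\RR^4$, with any number of components and any decoration by the Migdail-Wehrli module action. It is the order of a quotient of the first homology of a branched double-cover. The proof is algebraic, and rests on a spectral sequence from odd Khovanov homology to the cohomology of a line bundle on a power of an elliptic curve. We also show that all ribbon concordances induce injective maps over a ring $\Bbbk$ if and only if every odd integer is invertible in $\Bbbk$. In particular, the odd Levine-Zemke theorem is false over $\ZZ$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The odd Khovanov homology $OKh(L)$ of Ozsv\'ath-Rasmussen-Szab\'o \cite{ORS13} is functorial up to sign under link cobordisms in $\RR^3\times I$ \cite{MW24}. In \cite{MW26}, Migdail and Wehrli showed that it is a module over the exterior algebra of the coloring module $\col(L)=H_1(\Sigma(L\cup U);\ZZ)$. Here $U$ is a distant unknot and $\Sigma$ denotes the branched double-cover. They also assigned a map $OKh(F,c)$ to each link cobordism $F$ and each decoration $c\in\Lambda^*\col(F)$, where $\col(F)=H_1(\Sigma(F\cup\id_U);\ZZ)$. A dot on a sheet of $F$ is the simplest such decoration.

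If $F$ is closed, then $OKh(F,c)$ is an integer, defined up to sign. For a ribbon $2$-knot with one dot, it equals $|H_1(\Sigma(F);\ZZ)|$ by \cite[Theorem~7]{MW26}. Spyropoulos-Vidyarthi-Zhang \cite{SVZ26} used gauge theory to prove this for all $2$-knots, as conjectured in \cite{MW24}, and to show that a knotted torus evaluates to zero. Our main theorem evaluates every closed surface with every decoration. For an abelian group $A$, let $\|A\|$ be the order of $A$ if it is finite, and $0$ otherwise.

\begin{restatable}{theorem}{TheoremClosed}\label{thm:closed}
Let $F\subset\RR^3\times I$ be a closed oriented surface, not necessarily connected, and let $c_1,\dots,c_k\in\col(F)$. Then
\[
OKh(F,c_1\wedge\dots\wedge c_k)=\begin{cases}\pm\bigl\|\col(F)/\langle c_1,\dots,c_k\rangle\bigr\|&\text{if }\chi(F)=2k,\\ 0&\text{otherwise.}\end{cases}
\]
\end{restatable}

For connected $F$, this recovers the results of \cite{SVZ26} without any analysis. For surface-links it is new, and it can be restated as follows.

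\begin{corollary}\label{cor:det}
Let $F$ be nonempty and closed, and let $X$ be the double-cover of $S^4$ branched along $F$. If $b_2(X)>0$, then $OKh(F,-)=0$. If $b_2(X)=0$, then $\col(F)$ has rank $\chi(F)/2$, and
\[
OKh(F,-)=\pm|\Tors H_1(X;\ZZ)|\cdot\det,
\]
where $\det$ projects $\Lambda^*\col(F)$ to the top exterior power of $\col(F)/\Tors$, identified with $\ZZ$. In particular, any closed surface with $\chi(F)=2$ and one dot evaluates to $\pm\|H_1(X;\ZZ)\|$.
\end{corollary}

Surface-links give values that $2$-knots cannot. For example, spinning a link $L$ about one of its components yields a sphere together with some tori. Spinning preserves the link group and its meridians, so this surface with one dot evaluates to $\pm\det(L)$, which may be even or zero. Theorem~\ref{thm:closed} also has consequences for surfaces with boundary.

\begin{corollary}\label{cor:unlinks}
If $F$ is a cobordism between crossingless unlinks, then $OKh(F,-)$ is determined, up to one overall sign, by $\chi(F)$ and the group $\col(F)$ with the classes of the boundary circles.
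\end{corollary}

\begin{corollary}\label{cor:faithful}
If a nonempty link $L$ bounds an oriented surface in $B^4$ whose branched double-cover has $b_2=0$, then $OKh(L;\QQ)$ contains a free module of rank one over $\Lambda^*\col(L)\otimes\QQ$.
\end{corollary}

Corollary~\ref{cor:unlinks} cannot be extended to arbitrary links. Over $\mathbb{F}_2$, where the odd and even theories agree, the cobordism maps distinguish slice disks that are topologically isotopic \cite{HS24}.

In the even theory, closed surfaces were evaluated by Rasmussen and Tanaka \cite{Ra05,Ta06}. Rasmussen's method is to pass to Lee's deformation, and in \cite{SVZ26} its place is taken by Daemi's plane Floer homology \cite{Da15}. We follow the same strategy with a new, algebraic deformation. A connected link diagram has a Goeritz form $Q$ on a lattice $\Gamma$. For an elliptic curve $\EE$, this form defines a line bundle $\LL_Q$ on $\EE\otimes\Gamma$.

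\begin{restatable}{theorem}{TheoremSpectral}\label{thm:spectral}
Let $D$ be a connected link diagram, $p$ a prime, and $\EE$ an elliptic curve over $\ZZ_{(p)}$. There is a spectral sequence with second page $OKh(D;\ZZ_{(p)})$ that converges to $H^*(\EE\otimes\Gamma,\LL_Q)$. Up to signs, the action of $\col(D)$ on the second page is induced by the cup product with $H^1(\EE\otimes\Gamma,\OO)$.
\end{restatable}

Under this spectral sequence, suitably placed saddles become restriction to an abelian subvariety. This computes $OKh(F,c)$ up to a unit of $\ZZ_{(p)}$ for each $p$, and hence up to sign. We never need to lift Reidemeister maps to the deformation.

The bundles $\LL_Q$ go back to Looijenga \cite{Lo76}, and Gukov-Krushkal-Meier-Pei \cite{GKMP25} used them to build invariants of $3$- and $4$-manifolds. Our construction also draws on Bloom's description of the odd complex by the Tait graph \cite{Bl10}, on the diagonal arrangements of Eastwood-Huggett \cite{EH07}, and on mirror symmetry for the torus \cite{LP12}. Daemi's formula for the plane Floer cobordism maps \cite[Proposition~1.22]{Da15} has the same shape as Corollary~\ref{cor:det}, so a gauge-theoretic proof of that corollary may also be possible.

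Our second topic is ribbon concordance. Levine and Zemke \cite{LZ19} proved that ribbon concordances induce injections on even Khovanov homology. The odd analog was proved over $\QQ$ and $\ZZ/2^k$ in \cite[Theorem~8]{MW26}, leaving open the integers and the fields of odd characteristic. We show that it fails in all of these cases.

\begin{restatable}{theorem}{TheoremRibbon}\label{thm:ribbon}
For every nonempty link $L$ and every odd $a\geq1$, there is a ribbon concordance $C$ starting at $L$ such that, over every commutative ring $\Bbbk$,
\[
\ker OKh(C;\Bbbk)=\{y\in OKh(L;\Bbbk)\mid ay=0\}.
\]
\end{restatable}

\begin{corollary}\label{cor:rings}
Every ribbon concordance induces an injection on $OKh(-;\Bbbk)$ if and only if every odd integer is invertible in $\Bbbk$. The same holds if one considers only concordances of knots.
\end{corollary}

\noindent{\bf Conventions.}
Cobordisms are smooth and oriented, and rings are commutative and unital. Coefficients are in $\ZZ$ unless indicated. We use the type Y theory; see \cite[Theorem~2]{MW24} and \cite[Theorem~3]{MW26} for its equivalence with type X. A lattice is a free abelian group $M$ of finite rank, and $M^\vee$ is its dual.

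\noindent{\bf Organization.}
\textbf{Section~\ref{s:prelim}} collects the facts we need about odd Khovanov homology, Tait graphs and elliptic curves. \textbf{Section~\ref{s:spectral}} constructs the spectral sequence. \textbf{Section~\ref{s:closed}} proves Theorem~\ref{thm:closed} and its corollaries. \textbf{Section~\ref{s:ribbon}} treats ribbon concordances and does not use Sections~\ref{s:spectral} and~\ref{s:closed}.

\section{Preliminaries}\label{s:prelim}

\subsection{The Odd Khovanov Complex}\label{subs:complex}

For a resolution $D_\alpha$ of a link diagram $D$, let $V(D_\alpha)$ be the free abelian group on its circles, and let $|\alpha|$ be the number of $1$-resolutions. The odd complex is $C(D)=\bigoplus_\alpha\Lambda^*V(D_\alpha)$. The summand $\Lambda^\ell V(D_\alpha)$ has homological degree $|\alpha|-n_-$ and quantum degree $q=\rk V(D_\alpha)-2\ell+|\alpha|+n_+-2n_-$.

Each crossing carries an arrow that joins the two strands of its $0$-resolution. Each edge $\xi\colon\alpha\to\alpha'$ of the cube then has a map $f_\xi$. For a merge, $f_\xi$ is the quotient map. For a split, it is left multiplication by the new circle to the left of the arrow minus the new circle to its right.

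The two composites around a face are nonzero and agree up to sign, with one exception. On a \emph{ladybug face}, where two arrows $i,j$ have interleaved endpoints on one circle, both composites vanish. Give such a face the sign $\sigma=1$ if, after surgery along $j$, the head of $i$ lies on the circle to the left of $j$, and the sign $\sigma=-1$ otherwise. For instance, let $i$ run inside the unit circle from south to north, and let $j$ run outside it from west to east. Then $\sigma=-1$ for both orders of $i$ and $j$. Reversing an arrow negates $\sigma$. So $\sigma$ is independent of the order, and it distinguishes the two ladybug configurations of \cite{ORS13}.

The differential is $\sum\epsilon_\xi f_\xi$ for a \emph{sign assignment} $\epsilon$. This means that the faces other than ladybugs anticommute, and that the four signs around each ladybug face have product $\nu\sigma$, for a constant $\nu=\pm1$. The two values of $\nu$ are the types X and Y. We fix the value that gives type Y.

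A planar saddle $D\to D'$ determines a diagram with one more crossing, whose $0$- and $1$-resolutions are $D$ and $D'$. The saddle map is $(-1)^{|\alpha|}$ times the component of the differential in the new direction \cite[Section~3.9.3]{MW24}. Its mapping cone is therefore the complex of the larger diagram.

An edge $e$ of $D$ acts on $\Lambda^*V(D_\alpha)$ by right multiplication with the circle through $e$. This differs from the dot map of \cite{MW26} by a sign that depends only on $q$ \cite[Section~6.2]{MW26}.

\subsection{Coloring Modules and Decorated Cobordisms}\label{subs:facts}

The group $\col(D)$ is generated by the edges of $D$. At each crossing, the two overstrand edges are equal, and their sum equals the sum of the two understrand edges. For a cobordism $F$ given by a movie, $\col(F)$ is the sum of the coloring modules of the frames, with corresponding edges of consecutive frames identified. We use the following results of \cite{MW26}.

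\begin{enumerate}
\item[(F1)] Reidemeister moves induce isomorphisms of coloring modules. We have $\col(F)=H_1(\Sigma(F\cup\id_U))$, which is isomorphic to $H_1(\Sigma(F))\oplus\ZZ$ for nonempty $F$ (Section~4.2).
\item[(F2)] The map $OKh(F,c)$ is defined by inserting dot maps into a movie of $F$. It is linear in $c$, and it is isotopy invariant up to a sign independent of $c$. It respects composition up to signs determined by degrees. For $c\in\Lambda^k\col(F)$, it has quantum degree $\chi(F)-2k$ (Theorem~6 and Sections~4.5--4.6).
\item[(F3)] Let $\gamma$ be an arc from an edge $e$ of $D$ to an edge $e'$ that passes under the edges $b_1,\dots,b_s$, in this order. Its preimage in the branched double-cover represents, up to sign,
\[
[\widehat\gamma]=-e+2b_1-2b_2+\dots+(-1)^{s-1}2b_s+(-1)^se'\in\col(D).
\]
The identity cobordism with a tube along $\gamma$ induces the action of $\pm[\widehat\gamma]$ (Theorems~4 and~5).
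\item[(F4)] For a ribbon concordance $C$ with reflection $\overline C$, the number $a(C)=|H_1(\Sigma(C),\partial_-\Sigma(C))|$ is odd, and $OKh(\overline C\circ C)=\pm a(C)\id$ over any ring (Section~5.2).
\end{enumerate}

\subsection{Tait Graphs}\label{subs:tait}

Let $D$ be a nonempty connected diagram. Color its regions black and white in checkerboard fashion, with the unbounded region white. The Tait graph $G$ has the black regions as vertices and the crossings as edges. Orient its edges arbitrarily.

Let $\Gamma^\vee$ be the free abelian group on the black regions, and $\Gamma$ its dual. Let $\Omega$ be the free abelian group on the bounded white regions; the unbounded region counts as $0\in\Omega$. For a crossing $i$, put
\[
\beta_i=\text{head}-\text{tail}\in\Gamma^\vee,\qquad\omega_i=\text{left region}-\text{right region}\in\Omega.
\]
Put $\mu_i=-1$ if the $0$-resolution at $i$ separates the two black corners, and $\mu_i=+1$ if it joins them. The \emph{Goeritz form} is $Q=\sum_i\mu_i\,\beta_i\otimes\beta_i$. We also view it as a map $\Gamma\to\Gamma^\vee$.

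For a set $J$ of crossings, define $\delta_J\colon\Gamma\to\ZZ^J$ by $x\mapsto(\beta_i(x))_{i\in J}$. Let $G_J$ be the spanning subgraph with edge set $J$. Then $\coker\delta_J=H^1(G_J)$ and $\coker\delta_J^\vee=H_0(G_J)$, and both groups are free. When $J$ contains all crossings, $i\mapsto\omega_i$ identifies $\coker\delta_J$ with $\Omega$, because $G$ and its bounded faces form a contractible complex.

Send each edge of $D$ to the sum of its two adjacent regions in $W:=\Gamma^\vee\oplus\Omega$. Let $J(\alpha)$ be the set of crossings at which $D_\alpha$ joins the black corners.

\begin{lemma}\label{lem:tait}
This assignment induces identifications $\col(D)=\Gamma^\vee/Q(\Gamma)$ and, for $J=J(\alpha)$,
\[
V(D_\alpha)=W/\langle\beta_i\ (i\in J),\ \omega_i\ (i\notin J)\rangle=\coker\delta_J^\vee\oplus\coker\delta_J.
\]
\end{lemma}

\begin{proof}
The displayed quotient of $W$ is free on the bounded regions of $D_\alpha$. Each such region has exactly one outer boundary circle. So the map from $V(D_\alpha)$ is unitriangular with respect to nesting, and is an isomorphism. The second equality follows from the description of $\Omega$ above.

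Now consider the group generated by the edges of $D$, subject only to the relations that the two overstrand edges at a crossing have the same sum as the two understrand edges. It maps isomorphically to $W$. The inverse sends a region to the alternating sum of the edges met on a path to the unbounded region. Equating the two overstrand edges at $i$ adds the relation $\omega_i=\pm\mu_i\beta_i$, with a sign independent of $i$. Eliminating the $\omega_i$ turns the defining relations $\sum_i\beta_i(x)\omega_i=0$ of $\Omega$ into $Q(x)=0$.
\end{proof}

Thus $\beta\in\Gamma^\vee$ acts on $C(D)$ by right multiplication with its image in each $V(D_\alpha)$, and this induces the action of its class in $\col(D)$.

\subsection{Line Bundles on Powers of an Elliptic Curve}\label{subs:bundles}

Fix a prime $p$, let $R=\ZZ_{(p)}$, and let $\EE$ be an elliptic curve over $R$ with zero section $o$. One may take $y^2+y=x^3$ if $p\neq3$, and $y^2=x^3-x$ if $p=3$. For a lattice $M$, write $\EE_M=\EE\otimes M\cong\EE^{\rk M}$. Each $\beta\in M^\vee$ gives a homomorphism $\phi_\beta\colon\EE_M\to\EE$. Fix a generator $\zeta$ of $H^1(\EE,\OO)\cong R$. By the K\"unneth formula, $\beta\mapsto\phi_\beta^*\zeta$ gives an identification
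\[
H^*(\EE_M,\OO)=\Lambda^*M^\vee\otimes R
\]
that is natural in $M$.

Every symmetric form on $M$ can be written as $Q=\sum n_i\,\beta_i\otimes\beta_i$ with $n_i\in\ZZ$. Put $\LL_Q=\bigotimes\phi_{\beta_i}^*\OO(n_io)$. By the theorem of the cube and the symmetry of $\OO(o)$, the map $\beta\mapsto\phi_\beta^*\OO(o)$ is a quadratic function with values in $\operatorname{Pic}\EE_M$ \cite[Section~6]{Mu70}. Hence the isomorphism class of $\LL_Q$ depends only on $Q$. It is additive in $Q$ and compatible with maps of lattices; compare \cite[Section~4]{GKMP25}. Isomorphisms between these bundles are unique up to $R^\times$. We write $\mathcal H(M)=H^*(\EE_M,\LL_Q)$ when the form is understood.

\begin{lemma}\label{lem:unimodular}
Let $(M,Q)$ be unimodular.
\begin{enumerate}
\item[(a)] $\mathcal H(M)$ is a free $R$-module of rank one.
\item[(b)] Let $Z\subset M$ be an isotropic direct summand of rank $l=\frac12\rk M$. Then restriction takes a generator of $\mathcal H(M)$ to a generator of $H^l(\EE_Z,\OO)=\Lambda^lZ^\vee\otimes R$.
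\end{enumerate}
\end{lemma}

\begin{proof}
(a) On the fiber over $\mathbb F_p$, the map to the dual abelian variety defined by $\LL_Q$ is $\EE\otimes Q$, which is an isomorphism. By the Riemann-Roch and vanishing theorems \cite[Section~16]{Mu70}, the total cohomology of this fiber is one-dimensional. A perfect complex over $R$ with this property is a shift of $R$.

(b) Choose a complement $Z'$ of $Z$, and bases of $Z$ and $Z'$ that are dual under $Q$. Then $Q$ is the sum of $l$ hyperbolic forms and a form pulled back from $Z'$. The bundle of the hyperbolic form restricts on $\EE\times\{y\}$ to $\OO([-y]-o)$, which has no cohomology unless $y=o$.

Let $\pi\colon\EE_M\to\EE_{Z'}$ be the projection. It follows that all sheaves $\mathbf R^r\pi_*\LL_Q$ are supported on the zero section. That section is affine, so $H^l(\EE_M,\LL_Q)=H^0(\mathbf R^l\pi_*\LL_Q)$. The fibers of $\pi$ have dimension $l$, so $\mathbf R^l\pi_*$ commutes with base change. Restriction to the zero section therefore maps this group onto $H^l(\EE_Z,\OO)\cong R$. Now apply (a).
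\end{proof}

\section{A Spectral Sequence from Odd Khovanov Homology}\label{s:spectral}

In this section, morphisms in derived categories are graded, pullbacks are derived, and tensor products obey the Koszul sign rule. The symbol $\doteq$ means equality up to a unit of $R$.

\subsection{The Filtered Complex}\label{subs:filtered}

Consider the following complexes of line bundles on $\EE$, in which the underlined term has degree zero:
\[
T_-^0=\underline{\OO},\qquad T_-^1=[\,\underline{\OO(-o)}\to\OO\,],\qquad T_+^0=[\,\OO\to\underline{\OO(o)}\,],\qquad T_+^1=\underline{\OO}.
\]
Let $d_\pm\colon T^0_\pm\to T^1_\pm$ be the closed map of degree one given by the identity of the common term $\OO$. Adding $d_\pm$ to the differential of $T^0_\pm\oplus T^1_\pm$ gives a complex $N_\pm$ that is quasi-isomorphic to $\OO(\pm o)$.

We have $T^1_-\simeq\OO_o[-1]$ and $T^0_+\simeq\OO_o$. Up to shifts and units, $d_-$ is the quotient map $r\colon\OO\to\OO_o$, and $d_+$ is the class $g\in\Ext^1(\OO_o,\OO)$ of the extension $\OO\to\OO(o)\to\OO_o$. Using $g$ and $r$ in the opposite roles gives morphisms
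\[
\bar d_\pm\colon T^1_\pm\to T^0_\pm
\]
of degree zero in the derived category.

The composite $gr$ generates $H^1(\EE,\OO)$, because $H^1(\EE,\OO(o))=0$. The composite $rg$ generates $\Ext^1(\OO_o,\OO_o)\cong R$, as one sees from the Koszul resolution. We may therefore rescale $\bar d_-$, and choose a generator $\eta$ of $\Ext^1(\OO_o,\OO_o)$, so that
\begin{equation}\label{eqn:local}
\bar d_-d_-=\zeta,\qquad d_-\bar d_-=\nu\eta,\qquad\bar d_+d_+\doteq\eta,\qquad d_+\bar d_+\doteq\zeta.
\end{equation}
Here $\nu$ is the sign fixed in Subsection~\ref{subs:complex}. We also have $\eta r=0$, $g\eta=0$ and $\eta^2=0$, since the groups $\Ext^1(\OO,\OO_o)$, $\Ext^2(\OO_o,\OO)$ and $\Ext^2(\OO_o,\OO_o)$ vanish.

For a connected diagram $D$, write $\phi_i=\phi_{\beta_i}\colon\EE_\Gamma\to\EE$, and define
\[
\NN(D)=\bigotimes_i\phi_i^*N_{\mu_i}\simeq\LL_Q,\qquad T_\alpha=\bigotimes_i\phi_i^*T^{\alpha_i}_{\mu_i},\qquad H_\alpha=\mathbb H^*(\EE_\Gamma,T_\alpha).
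\]
Let $d_i$ and $\bar d_i$ be the maps induced by $d_{\mu_i}$ and $\bar d_{\mu_i}$ on the $i$th factor. The complex $\NN(D)$ is the sum of the $T_\alpha$, with $\sum_id_i$ added to the differential. Filtering its \v Cech complex by $|\alpha|$ gives a spectral sequence that converges to $\mathcal H(\Gamma)$. Its first page is $\bigoplus_\alpha H_\alpha$, with differential $\sum_id_i$. By the sign rule,
\begin{equation}\label{eqn:commute}
d_id_j=-d_jd_i\quad\text{and}\quad\bar d_id_j=d_j\bar d_i\qquad\text{for }i\neq j.
\end{equation}

\subsection{The Vertices of the Cube}

The $i$th factor of $T_\alpha$ is a shift of $\phi_i^*\OO_o$ if $i\in J(\alpha)$, and is $\OO$ otherwise. Let $\eta_i$ act on $H_\alpha$ through $\eta$ in the first case, and by zero in the second. Let $\beta\in\Gamma^\vee$ act by cup product with $\phi_\beta^*\zeta$.

These operators have degree one, square to zero and anticommute with each other. They anticommute with every $d_i$ and commute with every $\bar d_i$. For $\eta_i$ and the maps at the same crossing, this holds because $\eta r=0$ and $g\eta=0$. We pass to a right action by setting $y\cdot w=(-1)^{\deg y}wy$ for each of these operators $w$. Then all $d_i$ and $\bar d_i$ are right linear.

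\begin{lemma}\label{lem:vertex}
With $\omega_i$ acting as $\eta_i$, these operators make $H_\alpha$ a free right module over $\Lambda^*V(D_\alpha)\otimes R$ on one homogeneous generator $1_\alpha$. The degree of $1_\alpha$ increases by one along merges and is constant along splits.
\end{lemma}

\begin{proof}
Let $J=J(\alpha)$. Up to a shift, $T_\alpha$ is the pullback, along $\EE\otimes\delta_J$, of the structure sheaf $\OO_0$ of the zero section of $\EE\otimes\ZZ^J$. The group $\Ext^1(\OO_0,\OO_0)$ is the normal module $\operatorname{Lie}(\EE)\otimes\ZZ^J$, and the $\eta_i$ correspond to the standard basis of $\ZZ^J$. This description is natural under automorphisms of $\ZZ^J$, so we may change bases in both $\Gamma$ and $\ZZ^J$.

Since $\coker\delta_J$ is free, $\delta_J$ then becomes a direct sum of maps of three kinds. By the K\"unneth formula, it suffices to treat each of them.
\begin{itemize}
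\item For $\ZZ\to0$, we get $H^*(\EE,\OO)$. It is free over $\Lambda^*[\zeta]\otimes R$ on a generator of degree $0$.
\item For $\id\colon\ZZ\to\ZZ$, we get $H^*(\EE,\OO_o)=R$ in degree $0$. Both $\zeta$ and $\eta$ act by zero.
\item For $0\to\ZZ$, we get $o^*\OO_o=R[1]\oplus R$. By the Koszul resolution, it is free over $\Lambda^*[\eta]\otimes R$ on a generator of degree $-1$.
\end{itemize}
So $H_\alpha$ is free of rank one over the exterior algebra of $\coker\delta_J^\vee\oplus\coker\delta_J$, which is $V(D_\alpha)$ by Lemma~\ref{lem:tait}. Including the shift,
\[
\deg1_\alpha=\#\{i\in J\mid\mu_i=-1\}-b_1(G_J).
\]
An edge of the cube in direction $i$ adds $i$ to $J$ if $\mu_i=-1$, and removes it if $\mu_i=+1$. Adding an edge to $G_J$ either lowers $b_0$, which is a merge, or raises $b_1$, which is a split. The last claim follows.
\end{proof}

We identify $H_\alpha$ with $\Lambda^*V(D_\alpha)\otimes R$ by means of $1_\alpha$. Lemma~\ref{lem:vertex} shows that, on the whole cube,
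\begin{equation}\label{eqn:degree}
\text{cohomological degree}=|\alpha|-q/2+\text{constant}.
\end{equation}

\subsection{The Edges and Faces of the Cube}

At a crossing with $\mu_i=-1$, let the arrow point along the oriented edge of $G$. At the other crossings, choose any arrow. Let $a_i^0$ be the circle at the head of the arrow minus the circle at its tail, in a resolution with $\alpha_i=0$. Let $a_i^1$ be the circle on its left minus the circle on its right, in a resolution with $\alpha_i=1$.

Then $(a_i^0,a_i^1)$ is $(\beta_i,\omega_i)$ if $\mu_i=-1$, and $(\pm\omega_i,\pm\beta_i)$ if $\mu_i=+1$. So \eqref{eqn:local} gives, for homogeneous $y$ with $\alpha_i=0$ and $\alpha_i=1$ respectively,
\begin{equation}\label{eqn:neck}
\bar d_id_iy\doteq(-1)^{\deg y}\,y\cdot a_i^0,\qquad d_i\bar d_iy\doteq\nu(-1)^{\deg y}\,y\cdot a_i^1,
\end{equation}
with exact equalities when $\mu_i=-1$. Thus the $\bar d_i$ behave like the reversed saddles in Manion's dot-sliding homotopies \cite{Ma14}. We use them to determine the signs on ladybug faces.

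\begin{proposition}\label{prop:E1}
After rescaling the generators $1_\alpha$ by units, the first page of the spectral sequence is the type Y complex $C(D)\otimes R$.
\end{proposition}

\begin{proof}
Let $\xi\colon\alpha\to\alpha'$ be an edge in direction $i$. We first show that $d_i=u_\xi f_\xi$ on $H_\alpha$ for some $u_\xi\in R^\times$. Both maps are right linear over $\Lambda^*W$, so it is enough to compare them on $1_\alpha$.

If $\xi$ is a merge, then $d_i1_\alpha=u1_{\alpha'}$ with $u\in R$, for degree reasons. By \eqref{eqn:neck}, $u\,\bar d_i1_{\alpha'}\doteq1_\alpha\cdot a_i^0$. As $a_i^0$ is a difference of two distinct circles, the right side is not divisible by $p$. So $u$ is a unit.

If $\xi$ is a split, then $\bar d_i1_{\alpha'}=v1_\alpha$ with $v\in R$, and $v\,d_i1_\alpha\doteq1_{\alpha'}\cdot a_i^1$. For the same reason $v$ is a unit, and so $d_i1_\alpha\doteq1_{\alpha'}\cdot a_i^1$. This proves the claim.

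Now view $u$ as a $1$-cochain on the cube with values in $R^\times$, and let $\epsilon$ be a sign assignment. We show that $u$ and $\epsilon$ have the same coboundary. On a face that is not a ladybug, this follows from \eqref{eqn:commute}, because the two composites are nonzero.

On a ladybug face, the two arrows lie on opposite sides of a circle, and hence in regions of different colors. So we may name them $i$ and $j$ with $\mu_i=-1$. Index the four vertices by $\alpha_i\alpha_j$, and write
\[
d_i1_{00}=u_1\,1_{10}\cdot a_i^1,\quad d_j1_{10}=u_2\,1_{11},\quad d_j1_{00}=u_3\,1_{01}\cdot a_j^1,\quad d_i1_{01}=u_4\,1_{11}.
\]
The generators $1_{00},1_{10},1_{01}$ have a common degree $t$. The exact form of \eqref{eqn:neck} gives
\[
\bar d_i1_{10}=\nu(-1)^tu_1^{-1}\,1_{00},\qquad\bar d_i1_{11}=(-1)^tu_4^{-1}\,1_{01}\cdot a_i^0.
\]
Substituting these into $\bar d_id_j1_{10}=d_j\bar d_i1_{10}$ yields
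\[
u_1u_2\,a_i^0=\nu\,u_3u_4\,a_j^1\qquad\text{in }V(D_{01})\otimes R.
\]
By the definition of $\sigma$, we have $a_j^1=\sigma a_i^0\neq0$ in $V(D_{01})$. Therefore $u_1u_2/(u_3u_4)=\nu\sigma$, as required.

The cube is contractible, so $u/\epsilon$ is the coboundary of a $0$-cochain. Rescaling the $1_\alpha$ by this cochain turns $u$ into $\epsilon$.
\end{proof}

\TheoremSpectral*

\begin{proof}
Proposition~\ref{prop:E1} identifies the first page, and hence the second. Cup product with a \v Cech cocycle representing $\phi_\beta^*\zeta$ preserves the filtration. On $H_\alpha$, it is right multiplication by $\beta$ up to the sign $(-1)^{\deg}$. By Lemma~\ref{lem:tait}, the elements $\beta\in\Gamma^\vee$ generate $\col(D)$.
\end{proof}

\subsection{Saddles}\label{subs:saddles}

Let $D_0$ be a connected oriented diagram with Tait graph $G$ and Goeritz form $(\Gamma,Q)$. Let $B$ be a set of disjoint oriented planar saddles that lie in white regions, and let $D_1$ be the result of performing them. Each $i\in B$ adds an edge to $G$, and so defines an element $\beta_i\in\Gamma^\vee$. We call $B$ \emph{admissible} if these new edges form a forest.

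In that case, the $\beta_i$ with $i\in B$ are part of a basis of $\Gamma^\vee$. Their common kernel $\Gamma'$ is a direct summand of $\Gamma$ of corank $|B|$. The diagram $D_1$ is connected, its Tait graph is $(G\cup B)/B$, and its Goeritz form is the restriction $Q'$ of $Q$ to $\Gamma'$.

\begin{proposition}\label{prop:saddles}
Suppose that $B$ is admissible and that $D_0$ and $D_1$ represent unlinks. Then there are isomorphisms
\[
OKh(D_0;R)\cong\mathcal H(\Gamma),\qquad OKh(D_1;R)\cong\mathcal H(\Gamma'),
\]
each taking $-q/2$ to the cohomological degree plus a constant. Up to signs depending only on degrees, they take the action of $\Gamma^\vee$ to the cup product, and the composite of the saddle maps to restriction from $\EE_\Gamma$ to $\EE_{\Gamma'}$.
\end{proposition}

\begin{proof}
Replace each saddle by a crossing, to get a diagram $\widehat D$ whose $0$- and $1$-resolutions along $B$ are $D_0$ and $D_1$. Its Tait graph is $G\cup B$, and $\mu_i=-1$ for $i\in B$. Consider the subquotients
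\[
\NN_0=\NN(D_0),\qquad\NN_1=\NN(D_0)\otimes\bigotimes_{i\in B}\phi_i^*T^1_-
\]
of $\NN(\widehat D)$, filtered by the number of $1$-resolutions outside $B$. Let $\Psi\colon\NN_0\to\NN_1$ be the composite of the $d_i$ with $i\in B$. It is closed and preserves the filtration.

The last tensor factor of $\NN_1$ is a shifted Koszul resolution of $\OO_{\EE_{\Gamma'}}$. So $\NN_1$ computes $\mathcal H(\Gamma')$ up to a shift, and $\Psi$ induces restriction up to sign. On the other hand, apply Proposition~\ref{prop:E1} to $\widehat D$. It identifies the first pages of $\NN_0$ and $\NN_1$ with $C(D_0)\otimes R$ and $C(D_1)\otimes R$. It also identifies $\Psi$ with the composite of the saddle maps, up to a sign depending on $|\alpha|$.

The homology of an unlink lies in homological degree zero. The saddles are oriented, so $n_-(D_0)=n_-(D_1)$. Hence both second pages are concentrated in the same single filtration degree. They are therefore equal to the abutments, naturally with respect to $\Psi$ and cup products. The claim about gradings is \eqref{eqn:degree}.
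\end{proof}

\section{Closed Surfaces}\label{s:closed}

\subsection{Restriction to a Sublattice}

Let $(\Gamma,Q)$ be a lattice with a symmetric form, $\Gamma'\subset\Gamma$ a direct summand of corank $s$, and $Q'$ the restriction of $Q$ to $\Gamma'$. Assume that $\coker Q\cong\ZZ^m$ and $\coker Q'\cong\ZZ^n$. Let $P$ be the cokernel of the composite $\Gamma\xrightarrow{Q}\Gamma^\vee\to\Gamma'^\vee$.

\begin{proposition}\label{prop:lattice}
The lowest nonzero graded piece of $\mathcal H(\Gamma)$ and the highest nonzero graded piece of $\mathcal H(\Gamma')$ are free of rank one. Let $\theta$ and $\theta'$ be generators. Suppose that $m-s+n=2k\geq0$, and let $c_1,\dots,c_k\in\Gamma^\vee$. Then the coefficient of $\theta'$ in the restriction of $c_1\cdots c_k\,\theta$ to $\EE_{\Gamma'}$ is a unit times $\|P/\langle c_1,\dots,c_k\rangle\|$.
\end{proposition}

\begin{proof}
Let $N$ and $N'$ be the radicals of $Q$ and $Q'$. They have ranks $m$ and $n$. Since $\coker Q'$ is free, we can write $\Gamma'=N'\oplus M'$ with $M'$ unimodular. Then $M'$ is an orthogonal summand of $\Gamma$. Since $\coker Q$ is free, we get an orthogonal decomposition
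\[
\Gamma=N\oplus M\oplus M',\qquad N'\subset N\oplus M,
\]
with $M$ unimodular. Counting ranks gives $\rk M=s+n-m=2(n-k)$.

Let $Z\subset M$ be the smallest direct summand containing the projection of $N'$, and let $\pi\colon N'\to Z$ be that projection. The sublattice $Z$ is isotropic, so its rank $l$ is at most $n-k$.

We first compute $P$. Under $\Gamma\to\Gamma'^\vee=N'^\vee\oplus M'^\vee$, the summand $N$ maps to zero and $M'$ maps onto $M'^\vee$. The summand $M$ maps onto $\pi^\vee(Z^\vee)$, because it is unimodular. Let $z_1,\dots,z_l\in N'^\vee$ be the images of a basis of $Z^\vee$, and let $c_i'$ be the restriction of $c_i$ to $N'$. Then
\begin{equation}\label{eqn:P}
P/\langle c_1,\dots,c_k\rangle=N'^\vee/\langle z_1,\dots,z_l,c'_1,\dots,c'_k\rangle.
\end{equation}

By Lemma~\ref{lem:unimodular}(a), $\mathcal H(M)$ and $\mathcal H(M')$ are free on single generators $\theta_M$ and $\theta_{M'}$. The K\"unneth formula gives
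\[
\mathcal H(\Gamma)=\Lambda^*N^\vee\otimes\mathcal H(M)\otimes\mathcal H(M'),\qquad\mathcal H(\Gamma')=\Lambda^*N'^\vee\otimes\mathcal H(M').
\]
This proves the first claim. We may take $\theta$ to be the pullback of $\theta_M\otimes\theta_{M'}$ along $\Gamma\to M\oplus M'$. On $\Gamma'$, this projection equals $\pi\oplus\id$ and factors through $Z\oplus M'$. Also, $M'^\vee$ acts by zero on $\mathcal H(M')$, which lies in a single degree. So $c_1\cdots c_k\,\theta$ restricts to a unit times
\[
c_1'\wedge\dots\wedge c_k'\wedge\pi^\vee(\theta_M|_Z)\otimes\theta_{M'},\qquad\text{where }\theta_M|_Z\in\Lambda^*Z^\vee\otimes R.
\]

If $l<n-k$, this element has exterior degree less than $n$, so the coefficient of $\theta'$ is zero. In this case the group \eqref{eqn:P} is infinite, as required.

If $l=n-k$, then Lemma~\ref{lem:unimodular}(b) gives $\pi^\vee(\theta_M|_Z)\doteq z_1\wedge\dots\wedge z_l$. The coefficient of $\theta'$ is then a unit times the determinant of the $n$ vectors $c_1',\dots,c_k',z_1,\dots,z_l$ in $N'^\vee$. By \eqref{eqn:P}, this determinant is $\pm\|P/\langle c_1,\dots,c_k\rangle\|$.
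\end{proof}

\subsection{The Evaluation Formula}

\begin{lemma}\label{lem:normal}
Every nonempty closed oriented surface is isotopic to one with a movie of the following form: $m$ births; Reidemeister moves to a connected diagram $D_0$; an admissible set $B$ of saddles from $D_0$ to a diagram $D_1$; Reidemeister moves to a crossingless diagram; $n$ deaths.
\end{lemma}

\begin{proof}
Put the surface in the normal form of \cite{KSS82}, with all minima first, all maxima last, and the saddles given by disjoint bands on an unlink. Shrink the bands until they are short and planar. Make the diagram connected by Reidemeister II moves.

If a band lies in a black region, push a finger of a nearby strand over the whole band and its feet. The band then lies in a white region. Finally, at one foot of each band, pull out a short finger of the link with the foot at its tip, and apply a Reidemeister II move to the two sides of the finger. The tip becomes a new black region that meets no other foot. Each new edge of the Tait graph now has an endpoint that meets no other new edge and differs from its other endpoint. So these edges form a forest.
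\end{proof}

\TheoremClosed*

\begin{proof}
If $\chi(F)\neq2k$, the map vanishes for degree reasons, and for $F=\emptyset$ the claim is trivial. Otherwise, by (F2), we may assume that $F$ is as in Lemma~\ref{lem:normal}. With $s=|B|$, we have $m-s+n=2k$. We use the notation of Subsection~\ref{subs:saddles}.

By (F1) and Lemma~\ref{lem:tait}, $\coker Q=\col(D_0)\cong\ZZ^m$ and $\coker Q'=\col(D_1)\cong\ZZ^n$. The initial births, the final deaths and the Reidemeister moves add no generators or relations to $\col(D_0)$. The saddle $i\in B$ identifies two edges that border the same white region, and their difference is $\pm\beta_i$. Hence
\[
\col(F)=\Gamma^\vee/\bigl(Q(\Gamma)+\langle\beta_i\mid i\in B\rangle\bigr)=P.
\]
Lift $c_1,\dots,c_k$ to $\Gamma^\vee$, and place the decoration on the frame $D_0$.

The part of the movie before $D_0$ sends $1\in\ZZ$ to a generator of the highest quantum degree of $OKh(D_0)$. The part after $D_1$ maps the lowest quantum degree of $OKh(D_1)$ isomorphically to $\ZZ$, and kills the other degrees. Under Proposition~\ref{prop:saddles}, these become $\theta$ and the coefficient of $\theta'$, up to units. So Proposition~\ref{prop:lattice} shows that the integers
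\[
OKh(F,c_1\wedge\dots\wedge c_k)\qquad\text{and}\qquad\|\col(F)/\langle c_1,\dots,c_k\rangle\|
\]
agree up to a unit of $\ZZ_{(p)}$. This holds for every prime $p$, so they agree up to sign.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:det}]
We have $2-2b_1(X)+b_2(X)=\chi(X)=4-\chi(F)$. By (F1),
\[
\rk\col(F)=b_1(X)+1=\tfrac12\chi(F)+\tfrac12b_2(X).
\]
If $b_2(X)>0$, every quotient of $\col(F)$ by $\chi(F)/2$ elements is infinite, so $OKh(F,-)=0$. If $b_2(X)=0$, the linear map $OKh(F,-)$ kills torsion and vanishes outside exterior degree $\rk\col(F)$. It is therefore a multiple of $\det$. Evaluating on lifts of a basis of $\col(F)/\Tors$ gives the factor $\pm|\Tors H_1(X)|$.

For the last claim, the homomorphism $\col(F)\to\ZZ$ that sends every edge to $1$ shows that a dot $c$ generates a free direct summand. So $\col(F)/\langle c\rangle\cong H_1(X)$ by (F1).
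\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unlinks}]
Cap off both ends to get a closed surface $\widehat F$ with $\col(\widehat F)=\col(F)$. Let $y$ and $z$ be monomials in the lower and upper circles. By (F2), the top coefficient of $z\wedge OKh(F,c)(y)$ is $\pm OKh(\widehat F,z\wedge c\wedge y)$. Apart from one overall sign, the sign here is determined by the degrees, by $\chi(F)$ and by the numbers of circles. These coefficients determine $OKh(F,c)$, and Corollary~\ref{cor:det} computes them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:faithful}]
Use rational coefficients. Let $F\colon\emptyset\to L$ be the surface, and $Y$ its branched double-cover. By duality, $H_2(Y,\partial Y)=0$, so $H_1(\partial Y)\to H_1(Y)$ is injective. The Mayer-Vietoris sequence shows that the double of $Y$ has $b_2=0$. The double retracts onto $Y$, so $\col(L)$ injects into $\col(\overline F\circ F)$.

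Extend a basis of $\col(L)$ to a basis of $\col(\overline F\circ F)$ by elements of $\col(F)$ and $\col(\overline F)$. Let $c$ be the product of the added elements of $\col(F)$. By Corollary~\ref{cor:det} and (F2), the top exterior power of $\col(L)$ does not annihilate $OKh(F,c)(1)$. Every nonzero ideal of an exterior algebra contains the top power, so this class generates a free module.
\end{proof}

\section{Ribbon Concordances}\label{s:ribbon}

\subsection{Twisted Bands}

The examples come from adding many twists to the band of a ribbon disk. The effect of such twists on even Khovanov homology was studied through the skein sequence by Hedden-Watson \cite{HW18} and Wang \cite{Wa22}.

Fix an odd $a\geq1$. Take two circles $y_0,y_1$ side by side. Let $\gamma$ be an arc from $y_0$ to $y_1$ that passes under the circles $a-1$ times, in the order $y_1,y_0,\dots,y_1,y_0$, and passes over them at all other crossings. By (F3),
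\begin{equation}\label{eqn:gamma}
[\widehat\gamma]=-y_0+(a-1)(y_1-y_0)+y_1=a(y_1-y_0).
\end{equation}
Attach a band along $\gamma$, and apply an isotopy that makes it a planar saddle $P_0\to K_0$. Here $P_0$ is a diagram of the unlink and $K_0$ is a knot diagram.

Let $K_t$ be obtained by inserting $t$ half twists into the band, with the handedness for which the $0$-resolution of each new crossing cuts the band. Let $P_t$ be obtained from $K_t$ by cutting the band next to the twists. Thus $P_t$ is $P_0$ with $t$ positive kinks. Orient $K_t$, and orient $P_t$ compatibly. Let
\[
\psi_t\colon C(P_t)\to C(K_t),\qquad\bar\psi_t\colon C(K_t)\to C(P_t)
\]
be the two saddle maps.

\begin{lemma}\label{lem:divisible}
For large $t$, the map $\psi_t$ is chain homotopic to $a$ times a chain map, and $OKh(K_{t+1})$ contains an element of order $a$.
\end{lemma}

\begin{proof}
Write $H^r$ for the homology in unshifted degree $|\alpha|=r$. It does not depend on orientations, and it vanishes for $r<0$. The homology of $P_t$ is free and lies in a single degree $r_0$. This degree is independent of $t$ because the kinks are positive.

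The cone of $\bar\psi_t$ is the complex of $K_t$ with one more half twist, of the opposite handedness. A Reidemeister II move turns this diagram into $K_{t-1}$ and lowers the unshifted degree by one. So for $t\geq1$ there is an exact sequence
\[
H^{r-1}(K_{t-1})\longrightarrow H^r(K_t)\xrightarrow{\ \bar\psi_t\ }H^r(P_t)\longrightarrow H^r(K_{t-1}).
\]
For $r<r_0$, induction shows that $H^r(K_t)$ is a quotient of $H^{r-t}(K_0)$. It therefore vanishes when $t\geq r_0$. Consequently, for $t\geq r_0+1$, the map $\bar\psi_t$ is injective on $H^{r_0}(K_t)$, and this group is torsion-free. For $t\geq r_0+2$, the cokernel of $\bar\psi_t$ in degree $r_0$ embeds in $H^{r_0}(K_{t-1})$, so it is also torsion-free.

Fix such a $t$. The composite $\bar\psi_t\psi_t$ is induced by a tube along $\gamma$. By (F3) and \eqref{eqn:gamma}, it acts on the homology of the unlink as $\pm a(y_1-y_0)$. So for each class $y$, we have $\bar\psi_t\psi_t(y)=az'$ for some $z'$. Since the cokernel of $\bar\psi_t$ is torsion-free, $z'=\bar\psi_t(z)$ for some $z$. Since $\bar\psi_t$ is injective, $\psi_t(y)=az$.

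The complex $C(P_t)$ is a bounded free complex with free homology, so it is homotopy equivalent to its homology. Homotopy classes of chain maps out of it therefore correspond bijectively to maps on homology. This proves the first claim.

Now let $y$ generate the highest quantum degree of $H^{r_0}(P_t)$. Then $\bar\psi_t\psi_t(y)\neq0$, so $\psi_t(y)=az$ with $z$ of infinite order. Hence $z$ has order $a$ in the cokernel of $\psi_t$. The cone of $\psi_t$ is $C(K_{t+1})$, so this cokernel embeds in $OKh(K_{t+1})$.
\end{proof}

Torsion of every order was first found, in pretzel links, by Ebert-Schelstraete \cite{ES25}. We have included the second claim to keep the argument self-contained.

\subsection{Failure of Injectivity}

We need the standard K\"unneth isomorphism in a form that respects the cubes.

\begin{lemma}\label{lem:kunneth}
For disjoint diagrams $D$ and $D'$, there is an isomorphism $C(D)\otimes C(D')\cong C(D\sqcup D')$ that preserves the summand of each resolution.
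\end{lemma}

\begin{proof}
Let $s(\alpha')$ be the number of splits along any directed path from the $0$-resolution of $D'$ to $\alpha'$. For $y\in\Lambda^\ell V(D_\alpha)$ and $y'\in\Lambda^*V(D'_{\alpha'})$, send $y\otimes y'$ to $(-1)^{\ell s(\alpha')}y\wedge y'$. This takes $1\otimes f_{\xi'}$ to the corresponding edge map of $D\sqcup D'$. It does the same for $f_\xi\otimes1$, except for a factor $(-1)^{s(\alpha')}$ when $\xi$ is a split.

So the tensor product differential becomes a signed sum of edge maps, and all faces anticommute. A ladybug face belongs to one of the two factors, and the additional signs on it occur in pairs. The signs thus form a type Y assignment.
\end{proof}

\TheoremRibbon*

\begin{proof}
Let $D$ be a diagram of $L$, and let $t$ be as in Lemma~\ref{lem:divisible}. Define $C$ by the following movie. Create the circles $y_0,y_1$ next to $D$, and move them to $P_t$ by Reidemeister moves. Then perform the saddle $P_t\to K_t$. Finally, join $K_t$ to $D$ by a planar saddle, orienting $K_t$ so that this saddle is oriented. The result is a ribbon concordance from $L$ to $L\#K_t$.

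Apply Lemma~\ref{lem:kunneth} to $D$ and $K_{t+1}$. It shows that the first saddle induces $\pm\id\otimes\psi_t$. By Lemma~\ref{lem:divisible}, the chain map of $C$ is thus homotopic to $a$ times a chain map. This remains true after tensoring with $\Bbbk$. So $OKh(C;\Bbbk)$ kills every class $y$ with $ay=0$.

For the reverse inclusion, note that $H_1(\Sigma(C),\partial_-\Sigma(C))$ is the cokernel of $\col(L)\to\col(C)$. This group is generated by $y_0$ and $y_1$. The first saddle imposes $a(y_1-y_0)=0$. The second kills the class of an edge of $K_t$, which has the form $y_0+b(y_1-y_0)$ with $b\in\ZZ$. The group is therefore cyclic of order $a$. By (F4), $OKh(\overline C\circ C;\Bbbk)=\pm a\id$, so $a$ annihilates the kernel.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rings}]
If all odd integers are invertible in $\Bbbk$, then (F4) provides a left inverse for every ribbon concordance map. Conversely, suppose that an odd prime $p$ is not invertible. By Lemma~\ref{lem:divisible}, there is a knot $K$ for which $OKh(K)$ has a direct summand $\ZZ/p^r$ with $r\geq1$. By the universal coefficient theorem, $OKh(K;\Bbbk)$ contains the nonzero module $\Bbbk/p^r\Bbbk$. The concordance of Theorem~\ref{thm:ribbon} for $L=K$ and $a=p^r$ kills it.
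\end{proof}

\begin{remark}
Over a field of odd characteristic $p$, Theorem~\ref{thm:ribbon} with $a=p$ gives, from any nonempty link, a ribbon concordance that induces the zero map. Our results concern the cobordism maps themselves. We do not know whether the inequality $\dim OKh(L_0;\mathbb F_p)\leq\dim OKh(L_1;\mathbb F_p)$ nevertheless holds for every ribbon concordance $L_0\to L_1$.
\end{remark}

\end{document}
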